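# Diffusion limits for fully coupled rough slow–fast systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study slow–fast systems in which the slow variable is driven by a rough signal, the coefficient of that signal depends on the fast variable, and the fast dynamics depends on the slow variable. For fractional Brownian motion, the diffusion limit of such systems was left open by Hairer and Li. We prove this limit and identify its generator, which contains a drift created by the feedback. The convergence holds for almost every realisation of the signal. The signal need not be Gaussian or mixing, and may have any positive Hölder regularity. The result also covers a class of semilinear rough PDEs. For Hurst parameter $H>1/2$, we identify the fluctuations in the fully coupled averaging principle.

## 1. Introduction

Consider
$$
\begin{aligned}
dX^\varepsilon&=\big(A_1X^\varepsilon+F_0(X^\varepsilon,Y^\varepsilon)\big)dt+\kappa_\varepsilon F_i(X^\varepsilon,Y^\varepsilon)\,dB^{H,i},\\
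dY^\varepsilon&=\varepsilon^{-1}\big(A_2Y^\varepsilon+b(X^\varepsilon,Y^\varepsilon)\big)dt+\varepsilon^{-1/2}\sigma_l(X^\varepsilon,Y^\varepsilon)\,dW^l .
\end{aligned}\tag{1}
$$
Here $B^H$ is an $m$-dimensional fractional Brownian motion (fBm), $W$ is an independent finite-dimensional Brownian motion, and repeated indices are summed. There is *feedback* if $b$ or $\sigma$ depends on the slow variable.

**Previous results.** The strongest results we know fall into three groups.

* For $\kappa_\varepsilon=1$ and rough drivers, averaging was proved by Pei, Inahama and Xu [17] and by Inahama [9]. Li, Li, Pei and Xu [11] proved it for semilinear rough PDEs. These papers, and the recent [12], require the coefficient of the rough noise to be independent of the fast variable.
* For $\kappa_\varepsilon=1$ and $H>1/2$, Hairer and Li [7] proved averaging with feedback. See [14] for SPDEs. Li, Piernot, Sobczak and Ying [13] identified the fluctuations in the absence of feedback.
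* For $\kappa_\varepsilon=\varepsilon^{1/2-H}$ and $H>1/3$, Hairer and Li [8] proved convergence to a diffusion, assuming centred $F_i$ when $H>1/2$. Their slow variable is finite-dimensional. They state that they are "unable to cover the case when $X$ feeds back into the dynamics of $Y$". They also leave open convergence of flows with feedback, and convergence conditional on the fast process.

**What is new.** We solve the feedback problem of [8] (Theorem 1 and Corollary 2), and go further in four ways.

1. The convergence holds conditionally on almost every realisation of the driver.
2. The driver may be any stationary ergodic rough path with all moments, provided it is subdiffusive or the coefficient is centred. For fBm this covers $H>1/4$, and all $H\in(0,1)$ for scalar or mollified noise.
3. Both equations may be PDEs. For dissipative fast dynamics, the multi-point motions converge too.
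4. The fluctuation theorem of [13] holds with feedback (Theorem 3).

We require smooth coefficients and a fast diffusion, whereas [8, 13] allow more general autonomous Markov processes. In infinite dimensions our nonlinearities are regularising in space.

**Method.** Given the driver, the system is a time-inhomogeneous Markov process. We use perturbed test functions [10], with correctors that depend on the entire *future* of the driver, in the spirit of stationary correctors in random homogenisation. These remove the centred part of $F_i$. Its mean is removed by a rough flow, which we show tends almost surely to the identity.

## 2. Setting and results

**Spaces.** Let $\mathcal X,\mathcal Y$ be separable Hilbert spaces, possibly finite-dimensional. Let $A_1\le0$ be self-adjoint on $\mathcal X$ with compact resolvent and eigenbasis $(v_j)$. Let $A_2\le-\lambda<0$ be self-adjoint on $\mathcal Y$. For $k\in\mathbb Z$, the norm $|x|_k=|(1-A_1)^kx|$ defines a Hilbert space $\mathcal X_k$. We use the same notation for $y$ and for $z=(x,y)\in\mathcal Z=\mathcal X\times\mathcal Y$.

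For a smooth map $V$ from $\mathcal Z$ to $\mathcal X$, $\mathcal Y$ or $\mathbb R$, put
$$[V]_k(z)=\sup\big\{|D^jV(z)[h_1,\dots,h_j]|_k:\ 0\le j\le k,\ |h_i|_{-k}\le1\big\}.$$
Write $V\in\mathcal C$ if every $[V]_k$ is bounded. Let $\mathcal S$ be the space of real functions for which every $[f]_k$ has polynomial growth in $|z|$.

**We assume $F_0,F_i,b,\sigma_l\in\mathcal C$.** In finite dimensions this means $C_b^\infty$. For heat equations on a torus, an example is $\varphi*f(\varphi*x,\varphi*y)$ with $\varphi$ smooth and $f\in C_b^\infty(\mathbb R^2)$.

We also allow $\mathcal Y$ to be a compact connected manifold. The fast equation is then $dy=b\,dt+\sigma_l\circ dW^l$, derivatives in $y$ are taken in a finite atlas, and $|y|$ is read as $0$. The proofs are the same, since all our changes of variable fix $y$.

**The equation.** We work in fast time, with a small parameter $\theta$ and a fixed initial point $z_0=(x_0,y_0)$:
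$$
dx=\theta^2\big(A_1x+F_0(z)\big)dt+\theta F_i(z)\,d\mathbf B^i,\qquad
dy=\big(A_2y+b(z)\big)dt+\sigma_l(z)\,dW^l.\tag{2}
$$
Solutions are constructed in Section 3. They are the limits of classical solutions under smooth approximation of $\mathbf B$, which is also the interpretation used in [8].

**The fast dynamics.** Let $\mathcal L_x$ and $P^x_t$ be the generator and semigroup of the fast equation with $x$ frozen. We write $\mathcal L$ and $P_t$ when they act on functions of $(x,y)$. For $u\in\mathcal S$ depending only on $y$, let $\|u\|_{k,q}=\sup_y[u]_k(y)(1+|y|)^{-q}$.

**(M)** There are probability measures $\mu_x$ with all moments such that, for all $k,q$, there are $q',C,c>0$ with
$$\|P^x_tu-\mu_x(u)\|_{k,q'}\le Ce^{-ct}\|u\|_{k+1,q}\qquad\text{for all }x,t,u.$$

By Lemma 4, each of the following implies (M).

* **(E)** $\mathcal Y$ is finite-dimensional and $\mathcal L_x$ is elliptic, uniformly in $(x,y)$.
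* **(D)** $\mathcal Y$ is a Hilbert space, the $\sigma_l$ depend only on $x$, and $\sup_z\|D_yb(z)\|_{\mathcal Y\to\mathcal Y}<\lambda$.

Write $\Pi f(x)=\int f(x,y)\,\mu_x(dy)$ and $\bar F_i=\Pi F_i$.

**The driver.** We denote expectation over the driver by $\mathbf E$.

**(B)** $\mathbf B$ is a weakly geometric $\alpha$-Hölder rough path over $\mathbb R^m$, for some $\alpha\in(0,1/2]$, independent of $W$. Its increments are stationary, and ergodic under the unit time shift. Its homogeneous norm $\|\mathbf B\|_{[0,1]}$ has all moments.

The first two levels are $B_{s,t}$ and $\mathbb B_{s,t}$. For smooth paths, $\mathbb B^{ij}_{s,t}=\int_s^tB^i_{s,r}\,dB^j_r$. Put $\eta(t)=\mathbf E\,\mathbb B_{0,t}$, so that $|\eta(t)|\le C(1+t)^2$. We need one of two further conditions.

* **(S)** For some $h<1/2$ and all $p\ge1$, $\mathbf E|B_{0,t}|^p\le C_pt^{hp}$ for $t\ge1$.
* **(C)** $\bar F_i=0$ for $1\le i\le m$.

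Under (S), the limit $\Xi=\lim_n\eta(n)/n$ exists and is antisymmetric (Lemma 10). Under (C), set $\Xi=0$.

**The limit.** Define $\mathsf F_0f=D_xf[A_1x+F_0]$. For $i\ge1$, define $\mathsf F_if=D_xf[F_i]$ and $\bar{\mathsf F}_if=D_xf[\bar F_i]$. For $g=g(x)$ in $\mathcal S$, set
$$
\mathcal Ag=\Pi\mathsf F_0g+\Xi^{ij}\bar{\mathsf F}_i\bar{\mathsf F}_jg+\int_0^\infty\eta^{ij}(t)\,\Pi\mathsf F_i\mathcal L^2P_t\mathsf F_jg\,dt.\tag{3}
$$
With $U_i=\int_0^\infty\eta^{ij}(t)\mathcal L^2P_tF_j\,dt$, this reads $\mathcal Ag=Dg[A_1x+\beta]+\frac12\operatorname{tr}(aD^2g)$, where
$$
a=\Pi(F_i\otimes U_i+U_i\otimes F_i),\qquad
\beta=\bar F_0+\Xi^{ij}D\bar F_j[\bar F_i]+\Pi\big(D_xU_i[F_i]\big).\tag{4}
$$
A continuous process $X$ with $X_0=x_0$ *solves the martingale problem* if $g(X_t)-\int_0^t\mathcal Ag(X_s)\,ds$ is a local martingale for all $g=\langle\cdot,v_j\rangle$ and $g=\langle\cdot,v_j\rangle\langle\cdot,v_k\rangle$.

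**Theorem 1.** *Assume (M), (B), and either (S) or (C). Fix $T>0$ and let $X^\theta_t=x_{t/\theta^2}$.*

*(a) For almost every $\mathbf B$, the conditional laws of $X^\theta$ given $\mathbf B$ are tight in $C([0,T];\mathcal X)$ as $\theta\to0$. Every limit point solves the martingale problem.*

*(b) If $\dim\mathcal X<\infty$, or if (D) holds, the martingale problem has a unique solution in law. Hence $X^\theta$ converges in law to it, both for almost every $\mathbf B$ and unconditionally.*

*(c) Under (D), the limit solves*
$$dX=(A_1X+\beta(X))\,dt+\Sigma(X)\,d\mathcal W,\tag{5}$$
*where $\mathcal W$ is a cylindrical Wiener process and $\Sigma$ is Lipschitz in Hilbert–Schmidt norm. Solutions of (2) from finitely many initial points, with common noises, converge jointly to solutions of (5) with a common $\mathcal W$.*

For $H<1/2$, define as usual
$$(-\mathcal L)^{1-2H}=\Gamma(2H-1)^{-1}\int_0^\infty t^{2H-2}(P_t-1)\,dt.$$
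For $H>1/2$, replace $P_t-1$ by $P_t-\Pi$.

**Corollary 2.** *Let $H\in(0,1)\setminus\{1/2\}$, with $H>1/4$ if $m\ge2$. Assume (D), or assume (M) and $\dim\mathcal X<\infty$. If $H>1/2$, assume (C). For $\kappa_\varepsilon=\varepsilon^{1/2-H}$, the solution $X^\varepsilon$ of (1) converges in law to the diffusion with generator*
$$
\mathcal Ag=\Pi\mathsf F_0g+\tfrac12\Gamma(2H+1)\sum_{i=1}^m\Pi\,\mathsf F_i(-\mathcal L)^{1-2H}\mathsf F_ig.\tag{6}
$$
*Under (D) and for $H>1/4$, the conditional law given $W$ converges in probability to the same limit.*

*If $B^H$ is mollified at scale $\delta\varepsilon$, convergence in law holds without the restriction $H>1/4$. The coefficients of the limit converge to those of (6) as $\delta\to0$.*

**The feedback drift.** The outer $\mathsf F_i$ in (6) differentiates the operator $(-\mathcal L_x)^{1-2H}$ with respect to $x$. For example, take $x\in\mathbb R$, $y$ on the circle, $F_1=\sqrt2\cos y$, $\mathcal L_x=r(x)\partial_y^2$, and no slow drift. Then
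$$\mathcal Ag=\tfrac12\Gamma(2H+1)\,(r^{1-2H}g')'.$$
A drift appears although neither $F_1$ nor $\mu_x$ depends on $x$.

**Failure of ordinary averaging.** Take $H<1/2$, $\kappa_\varepsilon=1$, $A_1=0$ and $F_0=0$. In fast time, (1) is (2) with $\theta=\varepsilon^H$. So $X^\varepsilon_{\varepsilon^{1-2H}t}$ converges to a diffusion, and $X^\varepsilon$ is not tight if $a(x_0)\ne0$. The restriction in [9, 11, 17] therefore cannot be removed without rescaling.

For $H>1/2$ without centring, the same matrix $a$ governs the fluctuations.

**Theorem 3.** *Let $H>1/2$, $\kappa_\varepsilon=1$, $\dim\mathcal X<\infty$ and $A_1=0$. Assume (M). Let $\psi_t$ be the flow of the Young equation $d\bar X=\bar F_0(\bar X)dt+\bar F_i(\bar X)dB^{H,i}$, and put $\bar X_t=\psi_t(x_0)$, $J_t=D\psi_t(x_0)$. Then, in law in $C([0,T];\mathcal X)$ and jointly with $B^H$,*
$$\varepsilon^{1/2-H}(X^\varepsilon_t-\bar X_t)\ \Longrightarrow\ J_t\int_0^tJ_s^{-1}a(\bar X_s)^{1/2}\,d\mathcal W_s.$$
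*Here $\mathcal W$ is a Brownian motion independent of $B^H$, and $a$ is given by (4) with $\eta(t)=\frac12t^{2H}\mathrm{Id}$.*

## 3. Preliminaries

### 3.1 The frozen semigroup

A subset of $\mathcal S$ is *bounded* if, for each $k$, a single polynomial bounds $[f]_k$ for all its members. We define $\mathcal S_b$ and its bounded sets in the same way, using polynomials in $|y|$ only.

A family of functions is $O(\delta)$ if it is bounded after division by $\delta$. A family of operators is $O(\delta)$ if it maps each bounded set to an $O(\delta)$ family. We write $O_0(\delta)$ when only the bound with $k=0$ is asserted for the output.

The operators $\mathcal L$ and $\mathsf F_i$ are $O(1)$. For the unbounded terms this follows from $|A_1x|_{-k-1}\le|x|_{-k}$ and its analogue for $A_2$. Except for $\mathsf F_0$, they are also $O(1)$ on $\mathcal S_b$.

Itô's formula holds for $f\in\mathcal S$ along mild solutions: apply it to $(e^{\delta A_1}x,e^{\delta A_2}y)$ and let $\delta\to0$. Since $A_2\le-\lambda$ and $b,\sigma_l$ are bounded,
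$$\sup_{t\ge0}\mathbb E|y_t|^p\le C_p(1+|y_0|)^p\tag{7}$$
for any adapted input $x$.

Differentiating the frozen equation in $(x,y)$ and applying Gronwall's lemma in $|\cdot|_{-k}$ gives $P_t=O(1)$ on $\mathcal S$ and $\mathcal S_b$, locally uniformly in $t$. Thus $t\mapsto P_tf$ is smooth, and $\partial_tP_t=P_t\mathcal L=\mathcal LP_t$.

**Lemma 4.** *Each of (E) and (D) implies (M).*

*Proof.* Assume (E). The functions $(1+|y|^2)^{q/2}$, $q>0$, are Lyapunov functions, and the parabolic Harnack inequality gives a minorisation on compact sets. Both hold uniformly in $x$. Harris's theorem gives (M) for $k=0$. For $t\ge1$, interior parabolic estimates on cylinders of radius comparable to $(1+|y|)^{-1}$ give all derivatives, with a larger $q'$. For $t\le1$, differentiate the frozen equation.

Assume (D). Two frozen solutions with the same noise approach each other exponentially. So there is a unique invariant measure $\mu_x$, whose moments are bounded uniformly in $x$ by (7).

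The derivative $J_t=D_{y_0}y_t[h]$ solves $\dot J=(A_2+D_yb)J$, which is exponentially contracting in $\mathcal Y$. The difference $J_t-e^{tA_2}h$ solves this equation with zero initial value and a forcing of norm at most $Ce^{-\lambda t}|h|_{-k}$. Hence $|J_t|_{-k}\le Ce^{-ct}|h|_{-k}$. Higher derivatives solve the same equation with zero initial value, forced by multilinear expressions in lower ones. By induction they decay exponentially too.

This gives (M) for derivatives of positive order. For order zero, use
$$P^x_tu(y)-\mu_x(u)=\int\big(P_t^xu(y)-P_t^xu(y')\big)\mu_x(dy').\qquad\square$$

Put $\hat P_t=P_t-\Pi$.

**Lemma 5.** *On both $\mathcal S$ and $\mathcal S_b$, $\Pi=O(1)$ and $\hat P_t=O((1+t)^{-r})$ for every $r$.*

*Proof.* Fix $h_1,\dots,h_j\in\mathcal X$ with $|h_i|_{-k}\le1$. For $I\subset\{1,\dots,j\}$, let $\partial_I$ be the $x$-derivative in the corresponding directions, and let $u_I(t)=\partial_IP_tf(x,\cdot)$. Then
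$$\partial_tu_I=\mathcal L_xu_I+R_I,\qquad R_I=\sum_{I'\subsetneq I}(\partial_{I\setminus I'}\mathcal L_x)u_{I'},$$
and hence $u_I(t)=P_t^x\partial_If+\int_0^tP^x_{t-s}R_I(s)\,ds$.

We claim that every $y$-derivative of $u_I$ of positive order decays exponentially in the weighted norms. Neither $\mathcal L_x$ nor its $x$-derivatives has a term of order zero. So the claim for proper subsets of $I$ makes $R_I$ decay in all these norms. The integral formula and (M) then give the claim for $I$.

The differential equation now shows that $\partial_tu_I$ and all its $y$-derivatives decay exponentially. Each bound involves finitely many derivatives of $f$ at the same $x$, with constants independent of $x$. Integrate over $[t,\infty)$ and use the pointwise convergence $P_tf\to\Pi f$. $\square$

Pairing with vectors extends these bounds to $\mathcal X$-valued maps. In particular $\bar F_i,\beta\in\mathcal C$, and $a$ is bounded with bounded derivatives. Note also that $\Pi P_t=\Pi$, and that $P_tg=g$ when $g$ depends only on $x$.

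### 3.2 Flows and solutions

Every weakly geometric rough path has an *approximating sequence*: smooth paths whose lifts converge uniformly and have bounded rough path norms [6, Ch. 8].

**Lemma 6.** *Let $V_i\in\mathcal C$ take values in $\mathcal X$, and put $\mathsf V_if=D_xf[V_i]$. Let $\mathbf Z$ be a weakly geometric Hölder rough path on $[0,1]$. Let $\phi_t$ be the flow of $dx=V_i(x,y)\,d\mathbf Z^i$, $dy=0$.*

*The maps $\phi_t^{\pm1}-\mathrm{id}$ are bounded in $\mathcal C$ in terms of $\|\mathbf Z\|$. At each point, they and their directional derivatives converge along approximating sequences, uniformly in $t$.*

*If $\|\mathbf Z\|\le\rho\le1$, then $(\phi_t^{\pm1}-\mathrm{id})/\rho$ is bounded in $\mathcal C$, and $\Phi_tf=f\circ\phi_t$ satisfies*
$$
\begin{aligned}
\Phi_t&=1+Z^i_{0,t}\mathsf V_i+\mathbb Z^{ij}_{0,t}\mathsf V_i\mathsf V_j+O(\rho^3),\\
\Phi_t^{-1}&=1-Z^i_{0,t}\mathsf V_i+(Z^i_{0,t}Z^j_{0,t}-\mathbb Z^{ij}_{0,t})\mathsf V_i\mathsf V_j+O(\rho^3).
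\end{aligned}\tag{8}
$$

*Proof.* Consider $du=rV_i(x+u,y)\,d\mathbf Z'^i$, $u_0=0$, in $\mathcal X_k$, with parameters $(r,z)\in[-1,1]\times\mathcal Z_{-k}$. The vector fields are $C_b^\infty$. The solution is therefore smooth in $(r,z)$, with derivatives bounded in terms of $\|\mathbf Z'\|$ and continuous in the driver.

In finite dimensions this is [6, Ch. 11]. In a Hilbert space, apply the universal limit theorem [15, Ch. 5] to the system formed by $u$ and finitely many directional derivatives, cut off outside a ball. The cutoff is inactive for a time depending only on the stated bounds. Composing the flows over such time intervals gives the assertion.

Take $\mathbf Z'=\mathbf Z$ for the first part. For the second, let $\mathbf Z'$ be the dilation of $\mathbf Z$ by $1/\rho$, expand at $r=0$, and set $r=\rho$. For smooth drivers, the Taylor coefficients follow by iterating $f\circ\phi_t=f+\int_0^t(\mathsf V_if)\circ\phi_s\,dZ^i_s$. The general case follows by continuity. The inverse flow is driven by the time-reversed path. $\square$

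We construct solutions of (2) by a flow transformation, as in [3]. Fix $\mathbf B$. On $[n,n+1]$, let $\phi_t$ be the flow of $\theta F_i\,d\mathbf B^i$ from time $n$ to time $n+t$. Write $\phi_t^{-1}(z)=(x+\zeta_t(z),y)$ and $\mathcal L^\theta=\mathcal L+\theta^2\mathsf F_0$.

For smooth $B$, Itô's formula shows that (2) is equivalent to the following system for $\tilde z_t=(\tilde x_t,y_{n+t})=\phi_t^{-1}(z_{n+t})$. The fast equation is unchanged, and
$$
d\tilde x=\Big(\theta^2\big(A_1\tilde x-A_1\zeta_t(z)+F_0(z)\big)+\mathcal L^\theta\zeta_t(z)\Big)dt+D_y\zeta_t(z)[\sigma_l(z)]\,dW^l,\tag{9}
$$
where $z=\phi_t(\tilde z)$. The generator of $\tilde z$ is $\Phi_t\mathcal L^\theta\Phi_t^{-1}$.

This system makes sense for rough $\mathbf B$. Apart from $\theta^2A_1\tilde x$ and $A_2y$, its coefficients have linear growth and are Lipschitz on bounded sets. It therefore has a unique global mild solution with all moments [4]. We set $z_{n+t}=\phi_t(\tilde z_t)$.

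Along an approximating sequence, the coefficients converge pointwise, with uniform growth and local Lipschitz bounds. By Gronwall's lemma, $z$ is the limit in probability of the classical solutions, locally uniformly in time.

## 4. One unit of fast time

From now on, $\mathbb P$, $\mathbb E$ and $\|\cdot\|_p$ refer to $W$, with $\mathbf B$ fixed. Set
$$K_n=\sup_{j\ge0}\frac{1+\|\mathbf B\|_{[n+j,n+j+1]}}{1+j},\qquad\rho_n=\theta K_n.$$
The sequence $K_n$ is stationary and has all moments. By its definition and Birkhoff's theorem, almost surely,
$$
1+\|\mathbf B\|_{[n,n+1]}\le K_n,\qquad K_{n+j}\le(1+j)K_n,\qquad\sum_{n\le N}K_n^p\le C_pN\tag{10}
$$
for all $n,j$ and all $p,N\ge1$. The pathwise estimates in Sections 4 and 5 use nothing else about the driver. Our time horizon $N$ will be polynomial in $1/\theta$, so $\max_{n\le N}\rho_n\to0$. We may thus assume $\rho_n\le1$.

Single integrals of smooth kernels against $dB$ are defined by integration by parts. For a $C^2$ kernel on a closed triangle, define
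$$
\begin{aligned}
\iint_{u<s<t<c}k_{ij}(s,t)\,dB^i_sdB^j_t={}&k_{ij}(u,c)\mathbb B^{ij}_{u,c}+\int_u^c\partial_sk_{ij}(s,c)\mathbb B^{ij}_{s,c}\,ds\\
&-\int_u^c\partial_tk_{ij}(u,t)\mathbb B^{ij}_{u,t}\,dt-\iint_{u<s<t<c}\partial_s\partial_tk_{ij}\,\mathbb B^{ij}_{s,t}\,ds\,dt.
\end{aligned}\tag{11}
$$
This is an identity for smooth $B$, and the right side is continuous in $\mathbb B$. So identities between such integrals extend from smooth to rough drivers.

Given $\mathbf B$, the sequence $(z_n)$ is a Markov chain. Let $T_n$ be its transition operator from time $n$ to time $n+1$.

**Lemma 7.** *We have*
$$T_n=P_1+\theta T_n^{(1)}+\theta^2T_n^{(2)}+O_0(\rho_n^3),\tag{12}$$
*where $T^{(1)}_n=O(K_n)$ and $T_n^{(2)}=O(K_n^2)$ are given by*
$$
\begin{aligned}
T_n^{(1)}&=\int_n^{n+1}P_{s-n}\mathsf F_iP_{n+1-s}\,dB^i_s,\\
T_n^{(2)}&=\int_0^1P_s\mathsf F_0P_{1-s}\,ds+\iint_{n<s<t<n+1}P_{s-n}\mathsf F_iP_{t-s}\mathsf F_jP_{n+1-t}\,dB^i_sdB^j_t.
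\end{aligned}\tag{13}
$$
*Moreover,*
$$\mathbb E\Big[\sup_{t\le1}|x_{n+t}-e^{\theta^2tA_1}x_n|^p\,\Big|\,z_n\Big]\le C_p\rho_n^p(1+|z_n|)^p.\tag{14}$$

*Proof.* By Lemma 6, $\zeta_t/\rho_n$ is bounded in $\mathcal C$. So every coefficient of (9) other than $\theta^2A_1\tilde x$ is bounded by $C\rho_n(1+|\tilde z|)$. The usual moment estimates give (14). They also give $Q_t=O_0(1)$ for $t\le1$, where $Q_tf(z)=\mathbb E_zf(\tilde z_t)$.

Let $R_t=\Phi_t\mathcal L^\theta\Phi_t^{-1}-\mathcal L$. By (8) and the identity $B^iB^j=\mathbb B^{ij}+\mathbb B^{ji}$,
$$R_t=\theta B^i_{n,n+t}[\mathsf F_i,\mathcal L]+\theta^2\big(\mathsf F_0+\mathbb B^{ij}_{n,n+t}[\mathsf F_i,[\mathsf F_j,\mathcal L]]\big)+O(\rho_n^3).$$
Itô's formula for $s\mapsto P_{t-s}f(\tilde z_s)$ gives $Q_t=P_t+\int_0^tQ_sR_sP_{t-s}\,ds$. Use this identity three times. The term containing three factors $R$ is $O_0(\rho_n^3)$.

Since $T_n=Q_1\Phi_1$, we obtain an expansion (12). Its coefficients have the stated sizes, are independent of $\theta$, and are continuous in $(B,\mathbb B)$ under uniform convergence. For smooth $B$, the same iteration applied directly to (2) identifies them as (13). Continuity gives (13) in general. $\square$

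## 5. Correctors

Define operators on functions of $x$ by
$$d_n=B^i_{n,n+1}\bar{\mathsf F}_i,\qquad e_n=(\Xi^{ij}-\mathbb B^{ij}_{n,n+1})\bar{\mathsf F}_i\bar{\mathsf F}_j.$$
Call functions $g_n(x)$, $n\le N$, *transported* if they are bounded in $\mathcal S$, uniformly in $n$ and $\theta$, and
$$g_{n+1}=\big(1-\theta d_n+\theta^2(d_n^2+e_n)\big)g_n+O(\rho_n^3).\tag{15}$$

Define three further operators on functions of $x$:
$$
\begin{gathered}
\chi_n=\int_n^\infty\hat P_{t-n}\mathsf F_i\,dB^i_t=-\int_0^\infty B^i_{n,n+t}\,\mathcal L\hat P_t\mathsf F_i\,dt,\\
G_n=T_n^{(2)}+T_n^{(1)}\chi_{n+1}-\chi_nd_n+e_n,\qquad
\omega_n=\sum_{j\ge0}\hat P_jG_{n+j}.
\end{gathered}
$$
By (10), $|B_{n,n+t}|\le C(1+t)^2K_n$. Lemma 5 then gives $\chi_n=O(K_n)$ and $G_n,\omega_n=O(K_n^2)$. Put $\mathcal A_n=\Pi G_n$.

**Proposition 8.** *If $(g_n)$ is transported and $f_n=(1+\theta\chi_n+\theta^2\omega_n)g_n$, then*
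$$T_nf_{n+1}-f_n=\theta^2\mathcal A_ng_n+O_0(\rho_n^3).\tag{16}$$
*For deterministic $g$ and $x$, the sequence $\mathcal A_ng(x)$ is stationary and ergodic, with mean $\mathcal Ag(x)$.*

*Proof.* On functions of $x$, (13) gives $T_n^{(1)}=d_n+\int_n^{n+1}\hat P_{t-n}\mathsf F_i\,dB^i_t$. From this and the definitions,
$$T_n^{(1)}+P_1\chi_{n+1}=\chi_n+d_n,\qquad P_1\omega_{n+1}=\omega_n-(1-\Pi)G_n.\tag{17}$$
Expand $T_nf_{n+1}$ using (12) and (15). The term of order zero is $g_n$. The coefficient of $\theta$ is
$$(T_n^{(1)}+P_1\chi_{n+1}-d_n)g_n=\chi_ng_n.$$
The coefficient of $\theta^2$ is
$$\big(T_n^{(2)}+T_n^{(1)}\chi_{n+1}-(T_n^{(1)}+P_1\chi_{n+1})d_n+d_n^2+e_n+P_1\omega_{n+1}\big)g_n.$$
By (17), this equals $(G_n+P_1\omega_{n+1})g_n=(\omega_n+\mathcal A_n)g_n$. This proves (16).

The quantity $\mathcal A_ng(x)$ is a fixed function of the shifted driver, so it is stationary and ergodic. To find its mean, put
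$$k_{ij}(t)=\Pi\mathsf F_i\hat P_t\mathsf F_jg,\qquad I_{u,c}=\iint_{u<s<t<c}k_{ij}(t-s)\,dB^i_sdB^j_t.$$
By (13),
$$\Pi T_n^{(2)}g=\Pi\mathsf F_0g+\mathbb B^{ij}_{n,n+1}\bar{\mathsf F}_i\bar{\mathsf F}_jg+I_{n,n+1},$$
and, for $c>n+1$,
$$\Pi T_n^{(1)}\int_{n+1}^c\hat P_{t-n-1}\mathsf F_jg\,dB^j_t=I_{n,c}-I_{n+1,c}-I_{n,n+1}.$$
The left side is $O(K_n^2)$ uniformly in $c$, and converges to $\Pi T_n^{(1)}\chi_{n+1}g$. Since $\Pi\chi_n=0$, we obtain
$$\mathcal A_ng=\Pi\mathsf F_0g+\Xi^{ij}\bar{\mathsf F}_i\bar{\mathsf F}_jg+\lim_{c\to\infty}(I_{n,c}-I_{n+1,c}),\tag{18}$$
and the limit commutes with $\mathbf E$.

By (11) and stationarity, with indices contracted,
$$\mathbf EI_{0,c}=k(c)\eta(c)-2\int_0^ck'(t)\eta(t)\,dt+\int_0^c(c-t)k''(t)\eta(t)\,dt.$$
Also $\mathbf EI_{1,c}=\mathbf EI_{0,c-1}$. The functions $k,k',k''$ decay faster than any power, so
$$\mathbf E(I_{0,c}-I_{1,c})\longrightarrow\int_0^\infty k''(t)\eta(t)\,dt.$$
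As $k_{ij}''(t)=\Pi\mathsf F_i\mathcal L^2P_t\mathsf F_jg$, the mean is (3). $\square$

**Lemma 9.** *Let $(g_n)$ be transported. Let $\tau\le N$ be an integer-valued stopping time with $|x_n|\le R$ for $n<\tau$. Then*
$$g_{n\wedge\tau}(x_{n\wedge\tau})=g_0(x_0)+M_n+\theta^2\sum_{j<n\wedge\tau}\mathcal A_jg_j(x_j)+r_n,\tag{19}$$
*where $M$ is a martingale with $M_0=0$. Put $\Delta=\max_{n<\tau}\sup_{t\le1}|x_{n+t}-e^{\theta^2tA_1}x_n|$. For every $p$, with constants depending on $R$ and $p$,*
$$
\begin{gathered}
\|M_{n+1}-M_n\|_p\le C\theta K_n,\qquad\|\Delta\|_p\le C\theta N^{1/4},\\
\big\|\max_{n\le N}|r_n|\big\|_p\le C(\theta N^{1/4}+\theta^3N).
\end{gathered}\tag{20}
$$

*Proof.* We may take $p\ge4$. By (7) and (14), $|z_n|\mathbf 1_{n\le\tau}$ has all moments bounded uniformly in $n$. By (10), the maximum over $n\le N$ of variables with $L^p$ norms at most $C\rho_n$ has norm at most
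$$C\Big(\sum_{n\le N}\rho_n^p\Big)^{1/p}\le C\theta N^{1/4}.$$
This bounds $\Delta$ and $\max_{n\le\tau}|(f_n-g_n)(z_n)|$.

Set $M_n=\sum_{j<n\wedge\tau}\big(f_{j+1}(z_{j+1})-T_jf_{j+1}(z_j)\big)$. On $\{j<\tau\}$, (14) bounds $|x_{j+1}-x_j|_{-1}$ by $C\rho_j$ in every $L^p$. The same bound then holds for $f_{j+1}(z_{j+1})-g_{j+1}(x_j)$, and hence for the martingale increment.

Finally, sum (16). The remainder $r_n$ consists of two boundary values of $f-g$ and the accumulated errors from (16). The latter have norm at most $C\sum_j\rho_j^3\le C\theta^3N$. $\square$

## 6. Removing the mean of the noise coefficient

We need transported functions close to a prescribed $g$. Under (C), take $g_n=g$. Under (S), we use the following lemma.

**Lemma 10.** *Assume (B) and (S). Then $\mathbb B_{0,N}/N$ converges almost surely and in $L^1$ to a deterministic antisymmetric matrix $\Xi$.*

*Let $\hat{\mathbf B}$ be the level-two rough path whose increment over $[s,t]\subset[n,n+1]$ is*
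$$\exp\big((t-s)(B_{n,n+1}+\operatorname{Anti}\mathbb B_{n,n+1}-\Xi)\big).$$
*Almost surely, $(N^{-1/2}\hat B_{Ns,Nt},N^{-1}\hat{\mathbb B}_{Ns,Nt})_{0\le s\le t\le1}$ tends to zero in the $3/8$-Hölder rough path norm.*

*Proof.* Increase $h$ so that $2/5<h<1/2$, and fix $0<\gamma<1/2-h$. By (S) and the Borel–Cantelli lemma, almost surely
$$|B_{n,n'}|\le CN^\gamma(n'-n)^h\qquad\text{for all integers }0\le n<n'\le N.$$

Let $I_{j,k}=[k2^j,(k+1)2^j]$ and $D_{0,k}=\mathbb B_{k,k+1}$. For $j\ge1$, let $D_{j,k}$ be the tensor product of the increments of $B$ over the left and right halves of $I_{j,k}$. Split $[n,n']$ into maximal dyadic intervals, of which there are at most two of each length. Chen's relation gives
$$\mathbb B_{n,n'}=\sum_{j\ge0}\ \sum_{k:\,I_{j,k}\subset[n,n']}D_{j,k}+R_{n,n'},\tag{21}$$
where $|R_{n,n'}|$ is at most the square of the sum of $|B_I|$ over these maximal intervals. Thus $|R_{n,n'}|\le CN^{2\gamma}(n'-n)^{2h}$ and $\mathbf E|R_{0,N}|\le CN^{2h}$.

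For each $j$, the sequence $(D_{j,k})_k$ is stationary. Put
$$D_j^*=\sup_{r\ge1}\Big(\frac1r\sum_{k<r}|D_{j,k}|^5\Big)^{1/5}.$$
The maximal ergodic inequality gives $\mathbf ED_j^*\le C(\mathbf E|D_{j,0}|^{10})^{1/10}\le C2^{2hj}$. Hence $\sum_j2^{-j}D_j^*$ is integrable.

By Hölder's inequality, the $j$th inner sum in (21) has norm at most $2^{-j}D_j^*(n'-n)^{4/5}N^{1/5}$. With $u=(n'-n)/N$, we conclude that
$$N^{-1/2}|B_{n,n'}|\le CN^{\gamma+h-1/2}u^{2/5},\qquad N^{-1}|\mathbb B_{n,n'}|\le Cu^{4/5}.\tag{22}$$

Now take $[n,n']=[0,N]$. By Birkhoff's theorem, each inner sum divided by $N$ converges, and it is dominated by $2^{-j}D_j^*$. So $\mathbb B_{0,N}/N$ converges almost surely and in $L^1$. The limit is shift invariant by Chen's relation, hence deterministic. Its symmetric part is $\lim B_{0,N}^{\otimes2}/(2N)=0$.

At integer times, $\hat B_{n,n'}=B_{n,n'}$ and $\hat{\mathbb B}_{n,n'}=\mathbb B_{n,n'}-(n'-n)\Xi$. Within a unit interval, the homogeneous size of an increment is at most $C|t-s|^{1/2}$ times that of the whole increment. By (22), the rescaled paths are therefore bounded in the $2/5$-Hölder norm. They tend to zero uniformly, by (22), $\hat{\mathbb B}_{0,N}=o(N)$ and Chen's relation. Interpolation finishes the proof. $\square$

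Let $N=\lceil T/\theta^2\rceil$, and let $\hat\psi_t$ be the flow of $dx=\theta\bar F_i(x)\,d\hat{\mathbf B}^i$. Given $g=g(x)$ in $\mathcal S$, set $g_n=g\circ\hat\psi_n^{-1}$. Applying Lemma 6 on the rescaled interval $[0,N]$, together with Lemma 10, gives
$$g_n=g+O(\delta_\theta)\quad\text{uniformly in }n\le N,\qquad\text{with }\delta_\theta\to0.\tag{23}$$
The second expansion in (8), applied on $[n,n+1]$, is exactly (15). So $(g_n)$ is transported.

## 7. Proof of Theorem 1

Write $\varepsilon=\theta^2$ and $N=\lceil T/\varepsilon\rceil$. Fix $\mathbf B$ for which (10) holds and, under (S), the conclusion of Lemma 10 holds. For $\tau$ as in Lemma 9, equations (19), (20) and (23) give
$$g(x_{n\wedge\tau})=g(x_0)+M_n+\varepsilon\sum_{j<n\wedge\tau}\mathcal A_jg(x_j)+o(1).\tag{24}$$
The maximum over $n$ of the error tends to zero in every $L^p$, and so does $\Delta$.

**Step 1: compact containment.** Add a slow variable $w\in\mathcal X_2$, with $w_0=0$ and
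$$dw=\varepsilon F_0(z)\,dt+\theta F_i(z)\,d\mathbf B^i.$$
The enlarged system has slow operator $A_1\oplus0$. It satisfies all our assumptions except compactness of the resolvent, which has not yet been used. For smooth drivers, and hence for all drivers,
$$x_t=e^{\varepsilon tA_1}x_0+w_t+\varepsilon\int_0^te^{\varepsilon(t-s)A_1}A_1w_s\,ds.$$
Therefore $|x_t-e^{\varepsilon tA_1}x_0|_1\le(T+2)\sup_{s\le t}|w_s|_2$ for $t\le N$.

Apply (24) to the enlarged system, with
$$g=(1+|w|_2^2)^{1/2},\qquad\tau=N\wedge\min\Big\{n:\sup_{t\le n}|w_t|_2\ge R\Big\}.$$
Here $\mathsf F_ig\in\mathcal S_b$ for $0\le i\le m$. The computation leading to (18) therefore takes place in $\mathcal S_b$, and gives $|\mathcal A_ng|\le CK_n^2$ everywhere, with $C$ independent of $R$.

On the event $E_R=\{\sup_{t\le N}|w_t|_2\ge R\}$, we have $g(w_\tau)\ge R-2\Delta$. Taking expectations in (24) gives
$$\limsup_{\theta\to0}\mathbb P(E_R)\le C/R.$$
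Outside $E_R$, the path $X^\theta$ stays in the compact set
$$\{e^{tA_1}x_0:t\le T\}+\{x:|x|_1\le(T+2)R\}.$$

**Step 2: tightness.** Return to the original system. Take $R>|x_0|$ and
$$\tau=N\wedge\min\Big\{n:\sup_{t\le n}|x_t|\ge R\Big\}.$$
By Burkholder's inequality, (20), Cauchy–Schwarz and (10), for $p\ge2$,
$$\|M_{n'}-M_n\|_p^2\le C\varepsilon\sum_{n\le j<n'}K_j^2\le C\big(\varepsilon(n'-n)\big)^{1/2}.\tag{25}$$
The last expression also bounds the increments of the drift in (24). Motion between integer times is at most $\Delta+\varepsilon R$ in the norm $|\cdot|_{-1}$.

By Kolmogorov's criterion, each stopped coordinate $\langle X^\theta,v_j\rangle$ is tight. Step 1 removes the stopping. On a compact set, finite-dimensional projections approximate the identity uniformly. So $X^\theta$ is tight in $C([0,T];\mathcal X)$.

**Step 3: identification.** Let $g$ be one of the countably many test functions in the martingale problem. By Proposition 8, after discarding a null set of drivers,
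$$n^{-1}\sum_{j<n}\mathcal A_jg(x)\to\mathcal Ag(x)$$
for every $x$ in a countable dense set. On each ball, $\mathcal A_jg$ has supremum and Lipschitz constant at most $CK_j^2$.

Suppose that deterministic paths $\xi^\varepsilon$ converge to $\xi$ in $C([0,T];\mathcal X)$. Approximating $\xi$ by step functions with values in the dense set, and using (10), we get
$$\varepsilon\sum_{j<t/\varepsilon}\mathcal A_jg(\xi^\varepsilon_{\varepsilon j})\longrightarrow\int_0^t\mathcal Ag(\xi_s)\,ds\qquad\text{uniformly in }t\le T.\tag{26}$$

Let $X$ be a limit point of $X^\theta$. Let $S_R$ be the first time that $|X|$ reaches $R$, capped at $T$. For all but countably many $R$, this functional is almost surely continuous at $X$. By (24) and (26), the processes $M_{\lceil t/\varepsilon\rceil}$ then converge, jointly with $X^\theta$, to
$$g(X_{t\wedge S_R})-g(x_0)-\int_0^{t\wedge S_R}\mathcal Ag(X_s)\,ds.$$
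They are bounded in $L^2$, and are martingales for a filtration to which $X^\theta$ is adapted. The limit is therefore a martingale for the filtration of $X$. This proves (a).

Since solutions exist from every initial point and quadratic variations are nonnegative, it also follows that $a(x)\ge0$ for all $x$.

**Step 4: uniqueness.** If $\dim\mathcal X<\infty$, then $a$ is nonnegative and $C_b^2$, so $a^{1/2}$ is Lipschitz [18, §5.2]. The martingale problem is then well posed.

Now assume (D). Several copies of (2) with common noises form a system of the same type, again satisfying (D). By (4), its limiting drift acts separately on each copy, and its diffusion matrix has blocks
$$a(x,x')=\int\big(F_i(z)\otimes U_i(z')+U_i(z)\otimes F_i(z')\big)\,\mu_{x,x'}(dy,dy').$$
Here $\mu_{x,x'}$ is the invariant measure of two frozen copies.

By Step 3, all these block matrices are nonnegative. Thus $a(x,x')$ is a continuous positive definite kernel. Its Kolmogorov decomposition gives operators $\Sigma(x)$ from a separable Hilbert space to $\mathcal X$ with $a(x,x')=\Sigma(x)\Sigma(x')^*$.

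By Lemma 5 for two copies, $\operatorname{tr}a(x,x')$ is bounded and has bounded second derivatives. Hence
$$\|\Sigma(x)-\Sigma(x')\|_{\rm HS}^2=\operatorname{tr}\big(a(x,x)-a(x,x')-a(x',x)+a(x',x')\big)\le C|x-x'|^2.$$

By martingale representation [4, Ch. 8], any solution of the martingale problem for finitely many copies consists of mild solutions of (5) with a common $\mathcal W$. The coefficients are Lipschitz, so pathwise uniqueness holds. Uniqueness in law follows [16]. This proves (b) and (c) conditionally on $\mathbf B$. Dominated convergence gives the unconditional statements. $\square$

## 8. Fractional Brownian motion

### Proof of Corollary 2

In fast time, (1) is (2) with $\theta=\sqrt\varepsilon$ and the fBm $B_t=\varepsilon^{-H}B^H_{\varepsilon t}$. For $H>1/4$, use its canonical lift, which is the limit of mollifications and has all moments ([2] and [6, Ch. 15]). For $m=1$, use $\exp(B_{s,t})$.

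These lifts commute with time shifts, and the increments of fBm are mixing. So (B) holds. Condition (S) holds when $H<1/2$.

We have $\mathbb B^{ii}=(B^i)^2/2$, and the off-diagonal means vanish by symmetry. Thus $\eta(t)=\frac12t^{2H}\mathrm{Id}$ and $\Xi=0$. Two integrations by parts give
$$\int_0^\infty\tfrac12t^{2H}\mathcal L^2P_t\,dt=H(2H-1)\Gamma(2H-1)(-\mathcal L)^{1-2H}=\tfrac12\Gamma(2H+1)(-\mathcal L)^{1-2H}.$$
Theorem 1 now gives (6).

Mollified fBm satisfies (B) for all $H$ and $m$, and satisfies (S) for $H<1/2$. Its function $\eta_\delta$ converges pointwise to $\eta$, with a uniform polynomial bound. Lemma 5 and dominated convergence give convergence of the coefficients.

To condition on $W$, we use the two-replica argument from random walks in random environments [1]. Let $X^\varepsilon$ and $\tilde X^\varepsilon$ have the same $W$ and independent fractional drivers. The pair satisfies (D) and is driven by a $2m$-dimensional fBm. Since $\eta$ is diagonal, (4) shows that it converges to two independent copies of the limit $X$.

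For bounded continuous $\varphi$, taking expectations $E$ over all noises,
$$E\big[E[\varphi(X^\varepsilon)\mid W]^2\big]=E[\varphi(X^\varepsilon)\varphi(\tilde X^\varepsilon)]\longrightarrow(E\varphi(X))^2.$$
Together with convergence of the means, this gives $E[\varphi(X^\varepsilon)\mid W]\to E\varphi(X)$ in $L^2$. $\square$

### Proof of Theorem 3

Put $\theta=\varepsilon^H$, $\nu=\varepsilon^{H-1/2}$ and $N=\lceil T/\varepsilon\rceil$, so that $\theta^2N\le C\nu^2$. In fast time, (1) is (2) without slow drift, driven by
$$(\varepsilon^{1-H}t,\ \varepsilon^{-H}B^H_{\varepsilon t}).$$
The first component multiplies $F_0$. We use Sections 4 and 5 with $\Xi=0$. For $K_n$ we take a constant multiple of the quantity defined by the fractional component, which controls the joint lift.

By (18), $\mathcal A_n$ is a second-order differential operator without constant term. Write its second-order part as $\frac12\operatorname{tr}(a_nD^2)$, with $a_n$ symmetric. The time component contributes $O(\varepsilon^{1-H}K_n^2)$ to $a_n$. By Proposition 8, the remaining part is stationary and ergodic with mean $a$.

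The law of the fractional component does not depend on $\varepsilon$. Hence $\varepsilon\sum_{n\le N}K_n^p$ converges in probability, and $\varepsilon\sum_{n<t/\varepsilon}a_n(x)\to ta(x)$ in probability. Every sequence $\varepsilon\to0$ has a subsequence along which these limits hold almost surely for all integer $p$ and rational $t,x$. Fix such a subsequence and such a realisation of $B^H$. It suffices to prove convergence of the conditional laws in this situation.

For $v\in\mathcal X$, put $g_n=\langle\psi_{\varepsilon n}^{-1}(\cdot)-x_0,v\rangle$. By Lemma 6, both $(g_n)$ and $(g_n^2)$ are transported. Choose $R>1+\sup_{t\le T+1}|\bar X_t|$ and let $\tau=N\wedge\min\{n:|x_n|\ge R\}$. Define
$$V_n=\nu^{-1}\big(\psi^{-1}_{\varepsilon n}(x_n)-x_0\big)$$
for $n\le\tau$, and keep it constant afterwards.

*Tightness.* Divide (19) by $\nu$. The drift is $O(\nu)$, the remainder tends to zero in every $L^p$, and the martingale increments have norm at most $C\sqrt\varepsilon K_n$. As in (25), the interpolation of $V$ on the slow time scale is tight, and $\max_n|V_n|$ has bounded moments. Every limit is a continuous martingale starting at zero. Moreover,
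$$x_n-\bar X_{\varepsilon n}=\nu J_{\varepsilon n}V_n+O(\nu^2|V_n|^2)\qquad(n\le\tau),\tag{27}$$
so $\mathbb P(\tau<N)\to0$.

*Quadratic variation.* Apply (19) to $g_n^2$ and divide by $\nu^2$. Since $\chi_n(g_n^2)=2g_n\chi_ng_n$ and $g_n(x_n)=\nu\langle V_n,v\rangle$, the maximum of the boundary terms in the remainder has $L^2$ norm at most
$$C(\nu\theta N^{1/4}+\theta^2N^{1/2})=o(\nu^2).$$
The accumulated errors have norm at most $C\theta^3N=o(\nu^2)$. Also,
$$\mathcal A_n(g_n^2)=2g_n\mathcal A_ng_n+\langle a_n\nabla g_n,\nabla g_n\rangle,$$
and the first term contributes $O(\nu)$ after rescaling. Consequently,
$$\langle V_n,v\rangle^2-\varepsilon\sum_{j<n\wedge\tau}\langle a_j\nabla g_j,\nabla g_j\rangle(x_j)$$
is bounded in $L^2$ and differs from a martingale by $o(1)$ in $L^2$.

By (27) and the step-function argument used for (26), the sum at $n=\lceil t/\varepsilon\rceil$ converges in probability to
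$$\int_0^t\big\langle J_s^{-1}a(\bar X_s)(J_s^{-1})^*v,v\big\rangle\,ds.$$
Every limit of $V$ is thus a continuous martingale with this deterministic quadratic variation. It therefore has the law of $\int_0^\cdot J_s^{-1}a(\bar X_s)^{1/2}\,d\mathcal W_s$.

Finally, by (20) and Lemma 6, both $X^\varepsilon$ and $\bar X$ move by $O(\theta N^{1/4})=o(\nu)$ between grid points, uniformly in probability. Equation (27) completes the proof. $\square$
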